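\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,bm,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bal}{\bm{\alpha}}
\newcommand{\bla}{{\bm{\lambda}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Up}{\Upsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Meromorphic continuation of Liouville correlation functions]{Meromorphic continuation of Liouville correlation functions: beyond the pencil region}
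\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $n$-point correlation functions of Liouville Conformal Field Theory on the sphere, defined by Gaussian Multiplicative Chaos, extend meromorphically in the weights to all of $\CC^n$. This settles the question with which Huang's paper on the pencil region ends. For every $\gamma\in(0,2)$, every $n\geq3$ and every configuration of distinct points, we find all the poles and their exact orders, and we prove the reflection relation. The proof starts from the bootstrap formula of Guillarmou, Kupiainen, Rhodes and Vargas for real weights. Its main estimate is a bound on Virasoro conformal blocks which holds for all complex internal and external weights.
\end{abstract}
\keywords{Liouville Conformal Field Theory, Correlation Functions, Meromorphic Continuation, Conformal Blocks, Gaussian Multiplicative Chaos.}
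\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Liouville Conformal Field Theory goes back to Polyakov \cite{Pol}. Its correlation functions on the Riemann sphere,
\[
G_n(\bal;\bz)=\Big\langle\prod_{j=1}^nV_{\alpha_j}(z_j)\Big\rangle ,
\]
were constructed by David, Kupiainen, Rhodes and Vargas \cite{DKRV} from negative moments of Gaussian Multiplicative Chaos (GMC). They depend on $\gamma\in(0,2)$ and $\mu>0$. With $Q=\frac\gamma2+\frac2\gamma$, they are defined for weights in the Seiberg set
\[
\mathcal S_n=\Big\{\bal\in\RR^n:\ \alpha_j<Q\text{ for all }j,\ \ \sum_j\alpha_j>2Q\Big\}.
\]
Huang \cite{Hua} continued $G_n$ analytically to the pencil region, where $\Re\bal\in\mathcal S_n$ and $|\Im\alpha_j|<Q-\Re\alpha_j$ for all $j$. The closing remark of that paper suggests that $G_n$ should extend meromorphically to $\CC^n$. We prove this and determine the poles.

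\subsection{Main result}
Let $\NN=\{0,1,2,\dots\}$ and set
\[
\Lambda=\gamma\NN+\tfrac4\gamma\NN,\qquad
d(\lambda)=\#\big\{(k,l)\in\NN^2:\ k\gamma+\tfrac{4l}\gamma=\lambda\big\}.
\]
Thus $d=0$ outside $\Lambda$, and $d=1$ on $\Lambda$ when $\gamma^2$ is irrational. For $\varepsilon\in\{\pm1\}^n$ and $\lambda\in\Lambda$, let
\[
H_{\varepsilon,\lambda}=\Big\{\bal\in\CC^n:\ \sum_{j=1}^n\varepsilon_j(\alpha_j-Q)+(n-2)Q+\lambda=0\Big\}.
\]
These are the hyperplanes $\sum_j\alpha_j=2Q-\lambda$ and their images under the reflections $\alpha_j\mapsto2Q-\alpha_j$.

\begin{theo}[Main theorem]\label{th:main}
Let $\gamma\in(0,2)$, $\mu>0$, $n\geq3$, and let $z_1,\dots,z_n\in\CC$ be distinct.
\begin{enumerate}
\item The function $G_n(\cdot\,;\bz)$ extends from $\mathcal S_n$ to a meromorphic function on $\CC^n$.
\item Its polar set is exactly the union of the hyperplanes $H_{\varepsilon,\lambda}$. The order of the pole along $H_{\varepsilon,\lambda}$ is exactly $d(\lambda)$.
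\item For each $j$ we have $G_n(\dots,\alpha_j,\dots;\bz)=R(\alpha_j)\,G_n(\dots,2Q-\alpha_j,\dots;\bz)$, where
\begin{equation}\label{eq:R}
R(\alpha)=-\bigg(\pi\mu\frac{\Gamma(\frac{\gamma^2}4)}{\Gamma(1-\frac{\gamma^2}4)}\bigg)^{\frac2\gamma(Q-\alpha)}
\frac{\Gamma(-\frac\gamma2(Q-\alpha))\,\Gamma(-\frac2\gamma(Q-\alpha))}{\Gamma(\frac\gamma2(Q-\alpha))\,\Gamma(\frac2\gamma(Q-\alpha))}.
\end{equation}
\item Away from the hyperplanes $H_{\varepsilon,\lambda}$, the extension is jointly real analytic in $(\bal,\bz)$.
\end{enumerate}
\end{theo}

In particular, $G_n$ is holomorphic in the tube $\sum_j|\Re\alpha_j-Q|<(n-2)Q$ and in no larger connected open tube. This tube contains the pencil region, where our extension agrees with Huang's by the identity theorem.

\subsection{Relation to the work of Huang and to later results}
For $n=3$, Theorem~\ref{th:main} can be read off from the DOZZ formula \cite{DO,ZZ}, proved by Kupiainen, Rhodes and Vargas \cite{KRV}. For $n\geq4$, the rigorous results known to us cover only parts of $\CC^n$. Analyticity in a complex neighbourhood of $\mathcal S_n$ was shown in \cite{KRV}, and \cite{Hua} enlarged this neighbourhood to the pencil region. The state attached to one insertion was then continued up to the line $\Re\alpha=Q$ in \cite{GKRV1}, and to all $\alpha\in\CC$, with its reflection relation, in \cite{BGKRV}. These states define correlation functions as long as the integral over the zero mode converges. This gives the generalised Seiberg bounds of Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX}, whose domain for four points contains all weights with $\Re\alpha_j\leq Q$ and $\sum_j\Re\alpha_j>2Q$. In the boundary theory, Cercl\'e \cite{Cer} continued correlation functions meromorphically past the bound on the sum of the weights, to a complex neighbourhood of a larger real set.

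The answer in Theorem~\ref{th:main} is the one expected in physics \cite{GL,ZZ,Tes}. The idea that the poles arise when the contour of the bootstrap integral is pinched also comes from physics: see Teschner \cite{Tes} and Al.~Zamolodchikov \cite[Appendix~B]{Zam}.

\subsection{Input from the conformal bootstrap}
We start from the bootstrap formula of Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV1,GKRV2}, which we use only for $\bal$ in a small real cube. Three problems have to be solved in order to deform its contour.

First, the conformal blocks must be controlled for complex weights, uniformly along vertical lines. The blocks of \cite{GKRV2,BGKRX} are defined for almost every internal weight in the spectrum. The introduction of \cite{GKRV2} reports an extension of the four-point block to complex parameters by Ghosal, Remy, Sun and Sun, and Le Floch \cite{LeF} obtains a positive radius of convergence for generic complex central charge. Theorem~\ref{th:blocks} below gives an explicit bound for any number of points and all complex weights. We prove it by adding five free bosons to a unitary Verma module. Tensor products of unitary representations are also used to compare blocks of different central charges by Kousvos, Piazza and Vichi \cite{KPV}.

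Second, this bound lets us move the contour only when the points are close to a degenerate configuration. We reach all configurations with a lemma of Hartogs type and two additional insertions of weight zero.

Third, moving the contour produces many apparent poles. We exclude them using the symmetry of $G_n$ and its analyticity on $\mathcal S_{n'}$ for large $n'$. The remaining poles are shown to occur by computing one Laurent coefficient.

\section{Preliminaries}
\emph{Notations.} We write $\mathcal Z_n$ for the connected set of $n$-tuples of distinct points of $\CC$, and put
\[
a_j=\alpha_j-Q,\qquad s=\frac{\sum_j\alpha_j-2Q}\gamma,\qquad h(x)=\frac{Q^2-x^2}4,\qquad c=1+6Q^2 .
\]
Then $h(a_j)$ is the conformal weight of $V_{\alpha_j}$. We pass freely between $\bal$ and $\ba$. Constants $C$ depend only on $\gamma$ and $n$, and constants $C_r$ may also depend on $r$.

A \emph{real hyperplane} is the complex zero set of a nonconstant affine function with real coefficients. It \emph{involves} a variable if that variable has a nonzero coefficient. A \emph{denominator} is a nonzero entire function of $\bal$ whose zero set is a locally finite union of real hyperplanes. We shall use the inequality
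\begin{equation}\label{eq:super}
d(\lambda)+d(\lambda')-1\leq d(\lambda+\lambda'),\qquad\lambda,\lambda'\in\Lambda .
\end{equation}
It follows from $\#(E+E')\geq\#E+\#E'-1$, applied to the sets of integers $k$ that occur in the representations of $\lambda$ and $\lambda'$.

\subsection{Liouville correlation functions}
Let $|x|_+=|x|\vee1$. Let $M_\gamma$ be the GMC measure of the Gaussian field with covariance $\ln\frac{|x|_+|y|_+}{|x-y|}$, with reference measure $|x|_+^{-4}d^2x$. For $\bal\in\mathcal S_n$ and $\bz\in\mathcal Z_n$, the definition of \cite{DKRV,KRV} reads
\begin{equation}\label{eq:def}
G_n(\bal;\bz)=\frac2\gamma\mu^{-s}\Gamma(s)\prod_{j<k}|z_j-z_k|^{-\alpha_j\alpha_k}\,
\mathbb E\bigg[\bigg(\int_\CC\prod_j\Big(\frac{|x|_+}{|x-z_j|}\Big)^{\gamma\alpha_j}M_\gamma(d^2x)\bigg)^{-s}\bigg].
\end{equation}
We need three properties.
\begin{enumerate}[(P1)]
\item $G_n$ is symmetric in the pairs $(\alpha_j,z_j)$, and is unchanged when an insertion of weight $0$ is added. This is clear from \eqref{eq:def}.
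\item $G_n(\cdot\,;\bz)$ is real analytic on the convex open set $\mathcal S_n$ \cite{KRV}.
\item $G_n$ is locally bounded on $(\mathcal S_n\cap(0,Q)^n)\times\mathcal Z_n$. Indeed $|x|_+/|x-z_j|\geq(1+|z_j|)^{-1}$, and $M_\gamma(\CC)$ has negative moments of all orders.
\end{enumerate}

\subsection{The DOZZ formula}
The entire function $\Up=\Up_{\gamma/2}$ is given for $0<\Re x<Q$ by
\begin{equation}\label{eq:Ups}
\ln\Up(x)=\int_0^\infty\bigg(\zeta^2e^{-t}-\frac{\sinh^2(\zeta t/2)}{\sinh(\gamma t/4)\sinh(t/\gamma)}\bigg)\frac{dt}t,\qquad\zeta=\frac Q2-x .
\end{equation}
It satisfies $\Up(Q-x)=\Up(x)$ and
\begin{equation}\label{eq:shift}
\Up(x+b)=\frac{\Gamma(bx)}{\Gamma(1-bx)}\,b^{1-2bx}\,\Up(x),\qquad b\in\{\tfrac\gamma2,\tfrac2\gamma\}.
\end{equation}
Its zeros are the points $-\lambda/2$ and $Q+\lambda/2$ for $\lambda\in\Lambda$, with multiplicity $d(\lambda)$. We recall the proof of the following standard estimate in Appendix~\ref{app:Ups}.

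\begin{lemm}[Growth of $\Up$]\label{lem:Ups}
Let $\phi(y)=y^2\ln(1+|y|)$. For real $x,y$ with $|x|\leq r$ and $|y|\geq1$,
\[
\big|\ln|\Up(x+iy)|+\phi(y)\big|\leq Cy^2+C_r .
\]
\end{lemm}

Define
\[
K(x_1,x_2,x_3)=\prod_{\pm,\pm}\Up\Big(\frac{Q+x_1\pm x_2\pm x_3}2\Big)^{-1}.
\]
This function is even in each variable. Its poles are the hyperplanes $\pm x_1\pm x_2\pm x_3+Q+\lambda=0$, with order $d(\lambda)$. With $\hat\mu=\pi\mu\frac{\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}(\frac\gamma2)^{2-\gamma^2/2}$, the DOZZ constant is
\begin{equation}\label{eq:DOZZ}
C^{\rm DOZZ}(Q+x_1,Q+x_2,Q+x_3)=\Up'(0)\,\hat\mu^{-(Q+x_1+x_2+x_3)/\gamma}K(x_1,x_2,x_3)\prod_{j=1}^3\Up(Q+x_j).
\end{equation}
By \eqref{eq:shift}, the coefficient \eqref{eq:R} equals
\begin{equation}\label{eq:R2}
R(\alpha)=\hat\mu^{\frac2\gamma(Q-\alpha)}\,\Up(\alpha)/\Up(2Q-\alpha).
\end{equation}
It is proved in \cite{KRV} that $G_3=U\,C^{\rm DOZZ}$, with the elementary factor $U$ of \eqref{eq:U} below. This gives Theorem~\ref{th:main} for $n=3$. \emph{From now on $n\geq4$.}

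\subsection{Verma modules and conformal blocks}
We refer to \cite{KR} for the Virasoro algebra and its Fock representations. Let $\mathcal V_h$ be the Verma module of central charge $c$ with highest weight vector $v_h$. Its subspace of level $N$ has the basis $L_{-\nu}v_h$, indexed by the $\operatorname{par}(N)$ partitions $\nu$ of $N$. Let $S_N(h)$ be the Gram matrix of the Shapovalov form in this basis. It is positive definite whenever $h>0$ and the central charge exceeds $1$. Put
\[
p_{k,l}=\frac{k\gamma}2+\frac{2l}\gamma,\qquad D_N(p)=\prod_{kl\leq N}\Big(1-\frac{p^2}{p_{k,l}^2}\Big),
\]
where the indices of $p_{k,l}$ are always integers $k,l\geq1$. Since $p_{k,l}\geq\frac\gamma2\max(k,l)$,
\begin{equation}\label{eq:sum}
\sum_{kl\leq N}\frac1{p_{k,l}}\leq\frac4\gamma\sum_{k\geq1}\min\Big(1,\frac N{k^2}\Big)\leq\frac8\gamma\sqrt N .
\end{equation}
The next lemma is a known consequence of the Kac determinant formula; see Appendix~\ref{app:Gram}.

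\begin{lemm}[Poles of the inverse Gram matrix]\label{lem:Gram}
The entries of $D_N(p)S_N(h(p))^{-1}$ are polynomials in $p^2$.
\end{lemm}

For $h',\Delta,h\in\CC$ there is a unique bilinear form $\omega$ on $\mathcal V_{h'}\times\mathcal V_h$ with $\omega(v_{h'},v_h)=1$ and
\begin{equation}\label{eq:Ward}
\omega(L_{-m}v',v)-\omega(v',L_mv)=\omega(L_0v',v)-\omega(v',L_0v)+m\Delta\,\omega(v',v),\qquad m\in\mathbb Z .
\end{equation}
It gives the matrix elements of a primary field of weight $\Delta$ placed at the point $1$. Let $W_{N',N}(h',\Delta,h)$ be its matrix between the levels $N'$ and $N$. The entries are polynomials in $h',\Delta,h$.

The internal momenta are $\bp=(p_2,\dots,p_{n-2})$, and we always use the convention
\[
p_1=-a_1,\qquad p_{n-1}=a_n .
\]
For $\bN=(N_2,\dots,N_{n-2})\in\NN^{n-3}$ set $|\bN|=\sum_jN_j$ and $N_1=N_{n-1}=0$. Write $S^{(j)}=S_{N_j}(h(p_j))$ and $W^{(j)}=W_{N_j,N_{j-1}}(h(p_j),h(a_j),h(p_{j-1}))$. The conformal block is the series
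\begin{equation}\label{eq:block}
\mathcal F(\ba,\bp;\bq)=\sum_{\bN}F_{\bN}(\ba,\bp)\prod_{j=2}^{n-2}q_j^{N_j},\qquad
F_{\bN}=W^{(n-1)}(S^{(n-2)})^{-1}W^{(n-2)}\cdots(S^{(2)})^{-1}W^{(2)} .
\end{equation}
When $\Delta=0$ and $h'=h$, the form $\omega$ is the Shapovalov form, which pairs only equal levels. Consequently, if no $p_j$ equals $\pm p_{k,l}$,
\begin{equation}\label{eq:trivial}
\mathcal F=1\quad\text{when }\alpha_3=\dots=\alpha_{n-1}=0\text{ and }p_2^2=\dots=p_{n-1}^2 .
\end{equation}

\subsection{The bootstrap formula}
For $\bz\in\mathcal Z_n$ let $z_{i,j}=z_i-z_j$ and
\[
q_j(\bz)=\frac{z_{j,1}\,z_{j+1,n}}{z_{j,n}\,z_{j+1,1}},\qquad2\leq j\leq n-2 .
\]
We call $\bz$ \emph{ordered} if $|q_j(\bz)|<1$ for all $j$. Set
\begin{equation}\label{eq:U}
U(\bal;\bz)=\Big|\frac{z_{2,n}}{z_{1,2}z_{1,n}}\Big|^{2h(a_1)}\Big|\frac{z_{1,n-1}}{z_{n,1}z_{n,n-1}}\Big|^{2h(a_n)}\prod_{j=2}^{n-1}\Big|\frac{z_{1,n}}{z_{j,1}z_{j,n}}\Big|^{2h(a_j)} .
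\end{equation}
This factor is entire in $\bal$, even in each $a_j$, real analytic in $\bz$, and never zero.

\begin{theo}[Guillarmou--Kupiainen--Rhodes--Vargas]\label{th:GKRV}
There is $\kappa_n>0$ such that, for $\bal\in(Q/2,Q)^n$ and ordered $\bz$,
\[
G_n(\bal;\bz)=\kappa_nU(\bal;\bz)\int_{\RR_+^{n-3}}\prod_{j=2}^{n-1}C^{\rm DOZZ}(Q-p_{j-1},\alpha_j,Q+p_j)\prod_{j=2}^{n-2}|q_j|^{2h(p_j)}\,|\mathcal F(\ba,\bp;\bq)|^2\,d\mathbf P,
\]
where $\bp=i\mathbf P$ and $\bq=\bq(\bz)$.
\end{theo}
This is the formula for the sphere in \cite[Section~9]{GKRV2}; the case $n=4$ is the main theorem of \cite{GKRV1}. It is stated there with $z_1=0$ and $z_n=\infty$, so that $q_j=z_j/z_{j+1}$. The form above follows from the conformal covariance of $G_n$ \cite{DKRV}.

\subsection{A lemma of Hartogs type}
The following is a special case of the theorem of Bernstein and Siciak on separately analytic functions \cite{Sic}. A proof is included in Appendix~\ref{app:Hartogs}.

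\begin{lemm}\label{lem:Hartogs}
Let $A\subset\RR^n$ be a closed cube, $\Omega\subset\CC^m$ a connected open set, and $\Omega'\subset\Omega$ a nonempty open set. Let $f:A\times\Omega\to\CC$ be measurable, locally bounded, and holomorphic in the second variable. Suppose that $f$ agrees on $A\times\Omega'$ with a holomorphic function on $\CC^n\times\Omega'$. Then $f$ is the restriction of a holomorphic function on $\CC^n\times\Omega$.
\end{lemm}

\section{Local study: setup and statements}
We first study configurations for which all the $q_j$ are small. It is useful to treat $q_j$ and $\bar q_j$ as independent variables $e^{-\tau_j}$ and $e^{-\tilde\tau_j}$.

\subsection{Setup and notations}
For $L\geq0$ let $\Omega_L$ be the set of $w=(\tau_j,\tilde\tau_j)_{2\leq j\leq n-2}\in\CC^{2n-6}$ all of whose coordinates have real part larger than $L$. Define
\begin{align*}
\mathcal B(\ba,\bp;w)&=\prod_{j=2}^{n-2}e^{-(\tau_j+\tilde\tau_j)h(p_j)}\;\mathcal F(\ba,\bp;e^{-\tau})\,\mathcal F(\ba,\bp;e^{-\tilde\tau}),\\
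\varrho(\ba,\bp)&=\prod_{j=2}^{n-1}K(p_{j-1},a_j,p_j)\prod_{j=2}^{n-2}\Up(Q+p_j)\Up(Q-p_j),
\end{align*}
and
\begin{equation}\label{eq:I}
I(\ba;w)=\int_{(i\RR)^{n-3}}\varrho(\ba,\bp)\,\mathcal B(\ba,\bp;w)\prod_{j=2}^{n-2}\frac{dp_j}{2\pi i}.
\end{equation}
The integrand is even in every $a_j$ and every $p_j$. By \eqref{eq:DOZZ}, Theorem~\ref{th:GKRV} becomes
\begin{equation}\label{eq:GI}
G_n(\bal;\bz)=\kappa_n'\,U(\bal;\bz)\,\hat\mu^{-s}\prod_{j=1}^n\Up(\alpha_j)\;I(\ba;w(\bz)),\qquad\kappa_n'>0 .
\end{equation}
Here $w(\bz)$ is given by $\tau_j=-\ln q_j(\bz)$ and $\tilde\tau_j=\bar\tau_j$, for any branch of the logarithm.

\subsection{Growth of the conformal blocks}
Let $T_r$ be the set of $(\ba,\bp)$ with $|a_j|<r$ and $|\Re p_j|<r$ for all $j$.

\begin{theo}[Estimate for the blocks]\label{th:blocks}
For all $\bN$ and all complex $\ba,\bp$,
\[
\Big|F_{\bN}(\ba,\bp)\prod_{j=2}^{n-2}D_{N_j}(p_j)\Big|\leq\exp\Big(C(1+|\ba|+|\bp|)\sqrt{|\bN|}\Big).
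\]
\end{theo}

\begin{coro}\label{cor:blocks}
The series $\widehat{\mathcal F}=\mathcal F\prod_{j=2}^{n-2}\Up(Q+p_j)$ converges to a holomorphic function of $(\ba,\bp)\in\CC^{2n-3}$ and of $\bq$ in the unit polydisc. If $(\ba,\bp)\in T_r$ and $|q_j|\leq e^{-1}$ for all $j$, then
\[
|\widehat{\mathcal F}(\ba,\bp;\bq)|\leq C_r\exp\Big(C|\Im\bp|^2-\sum_{j=2}^{n-2}\phi(\Im p_j)\Big).
\]
\end{coro}
It is essential that $C$ does not depend on $r$. This is why one value of $L$ serves for all weights in the next theorem.

\subsection{Continuation near a degenerate configuration}
For $\bla=(\lambda_2,\dots,\lambda_{n-1})\in\Lambda^{n-2}$ write $|\bla|=\sum_j\lambda_j$ and define
\begin{gather*}
p_j^{\bla}=-Q+\sum_{k=j+1}^n\alpha_k+\sum_{k=j+1}^{n-1}\lambda_k\qquad(2\leq j\leq n-2),\\
g_{\bla}(\bal)=\prod_{j=2}^{n-1}\frac1{\Up(\alpha_j+\frac{\lambda_j}2)}\;\prod_{j=2}^{n-2}\frac{\Up(Q+p_j^{\bla})\,\Up(Q-p_j^{\bla})}{\Up(Q+p_j^{\bla}+\frac{\lambda_j}2)\,\Up(Q-p_j^{\bla}+\frac{\lambda_{j+1}}2)} .
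\end{gather*}

\begin{theo}[Local version of the main theorem]\label{th:local}
There are $L,\delta>0$ such that \eqref{eq:I} defines a holomorphic function on $\{|\ba|<\delta\}\times\Omega_L$ with the following properties.
\begin{enumerate}
\item There is a denominator $\Theta$ such that $\Theta I$ extends holomorphically to $\CC^n\times\Omega_L$. The resulting extension of $I$ is even in each $a_j$.
\item Every polar hyperplane of $I$ which involves both $a_1$ and $a_n$ is one of the $H_{\varepsilon,\lambda}$, and has order at most $d(\lambda)$.
\item Let $\lambda\in\Lambda$. At generic points of the hyperplane $\gamma s+\lambda=0$,
\begin{equation}\label{eq:lead}
(\gamma s+\lambda)^{d(\lambda)}I(\ba;w)=\sum_{|\bla|=\lambda}c_{\bla}\,\frac{g_{\bla}(\bal)\,\mathcal B(\ba,\bp^{\bla};w)}{\Up(\alpha_1+\frac{\lambda_2}2)\,\Up(\alpha_n+\frac{\lambda_{n-1}}2)} .
\end{equation}
The constant $c_{\bla}$ is nonzero if and only if $\sum_j(d(\lambda_j)-1)=d(\lambda)-1$.
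\end{enumerate}
\end{theo}

\section{Local study I: free field method}
We write $F_{\bN}$ as a product of free field vertex operators and projections. The vertex operators are easy to bound. The projections are orthogonal when the momenta are real, and the maximum principle controls them when the momenta are complex.

\subsection{Free field representation}
Consider five free bosons $J_m=(J_m^1,\dots,J_m^5)$, with $[J_m^i,J_{m'}^{i'}]=m\,\delta_{i,i'}\delta_{m+m',0}$. Let $\mathcal K$ be the tensor product of their Fock space with the Verma module of central charge $c-5>1$ and highest weight $Q^2/4$. Denote the generators of this Verma module by $L_m'$, and the vacuum vector of $\mathcal K$ by $\mathbf 1$.

The space $\mathcal K=\bigoplus_N\mathcal K_N$ is graded by the total level. The product $\langle\cdot,\cdot\rangle$ of the Fock and Shapovalov forms is positive definite on the real span of the monomial basis. Hence each $\mathcal K_N$ is the complexification of a finite dimensional Euclidean space. On $\mathcal K$ and on $\CC^5$, scalar products and transposes will be complex bilinear, and norms will be Hermitian.

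For $\xi\in\CC^5$ put $J_0=\xi$ and
\[
L_m(\xi)=L'_m+\frac12\sum_{k\in\mathbb Z}{:}J_k\cdot J_{m-k}{:}\,.
\]
These operators represent the Virasoro algebra with central charge $c$, and $L_m(\xi)^T=L_{-m}(\xi)$. The vector $\mathbf 1$ has highest weight $h_\xi=\frac{Q^2}4+\frac12\xi\cdot\xi$. Thus $h_\xi=h(p)$ when $p^2=-2\,\xi\cdot\xi$.

Let $\Phi_N(\xi):\CC^{\operatorname{par}(N)}\to\mathcal K_N$ send the basis vector indexed by $\nu$ to $L_{-\nu}(\xi)\mathbf 1$. It is polynomial in $\xi$, and $\Phi_N(\xi)^T\Phi_N(\xi)=S_N(h_\xi)$. Define
\[
\Pi_N(\xi)=\Phi_N(\xi)\,S_N(h_\xi)^{-1}\,\Phi_N(\xi)^T .
\]
For $\eta\in\CC^5$ let $A_\eta=\sum_{m\geq1}\frac1m\,\eta\cdot J_m$ and $E_\eta=e^{A_\eta^T}e^{-A_\eta}$. Write $E_\eta^{N',N}:\mathcal K_N\to\mathcal K_{N'}$ for the components of $E_\eta$. This is the usual vertex operator from momentum $\xi$ to momentum $\xi+\eta$, placed at the point $1$. It is a primary field of weight $\frac12\eta\cdot\eta$ for the bosons and it commutes with the $L'_m$, so
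\[
L_m(\xi+\eta)E_\eta-E_\eta L_m(\xi)=L_0(\xi+\eta)E_\eta-E_\eta L_0(\xi)+\tfrac m2(\eta\cdot\eta)E_\eta .
\]
Moreover $\langle\mathbf 1,E_\eta\mathbf 1\rangle=1$. Uniqueness in \eqref{eq:Ward} therefore gives
\begin{equation}\label{eq:WE}
W_{N',N}(h_{\xi+\eta},\tfrac12\eta\cdot\eta,h_\xi)=\Phi_{N'}(\xi+\eta)^T\,E_\eta^{N',N}\,\Phi_N(\xi).
\end{equation}

\subsection{Two norm estimates}
\begin{lemm}\label{lem:E}
For $\eta\in\CC^5$ we have $\|E_\eta^{N',N}\|\leq\exp\big(2|\eta|(\sqrt N+\sqrt{N'})\big)$.
\end{lemm}
\begin{proof}
The operator $A_\eta$ preserves $\mathcal K_{\leq N}=\bigoplus_{k\leq N}\mathcal K_k$, and $\sum_{m\geq1}J_{-m}\cdot J_m$ is the level operator of the bosons. For $v\in\mathcal K_{\leq N}$, the Cauchy--Schwarz inequality gives
\[
\|A_\eta v\|\leq|\eta|\Big(\sum_{m\geq1}m^{-2}\Big)^{1/2}\Big(\sum_{m\geq1}\sum_{i=1}^5\|J_m^iv\|^2\Big)^{1/2}\leq2|\eta|\sqrt N\,\|v\| .
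\]
Hence $e^{\pm A_\eta}$ has norm at most $e^{2|\eta|\sqrt N}$ on $\mathcal K_{\leq N}$. The claim follows from $\langle v',E_\eta v\rangle=\langle e^{A_\eta}v',e^{-A_\eta}v\rangle$.
\end{proof}

\begin{lemm}\label{lem:Pi}
For $\xi\in\CC^5$ and $p^2=-2\,\xi\cdot\xi$ we have $\|D_N(p)\Pi_N(\xi)\|\leq\exp(C|\xi|\sqrt N)$.
\end{lemm}
\begin{proof}
By Lemma~\ref{lem:Gram}, $f(\xi)=D_N(p)\Pi_N(\xi)$ is a polynomial in $\xi$. For $x\in\RR^5$ we have $h_x>0$, and $\Pi_N(x)$ is the orthogonal projection onto the range of $\Phi_N(x)$. Therefore
\[
\|f(x)\|\leq\prod_{kl\leq N}\big(1+2|x|^2/p_{k,l}^2\big),\qquad x\in\RR^5 .
\]
Now fix $\xi=x+iy$ with $x,y\in\RR^5$, and let $b_{k,l}=\sqrt2\,|\xi|/p_{k,l}$. For real $t$ we have $|x+ty|^2\leq(1+t^2)|\xi|^2$, and $1+b^2(1+t^2)\leq|1+b-ibt|^2$ for $b\geq0$. So the rational function
\[
t\longmapsto f(x+ty)\prod_{kl\leq N}(1+b_{k,l}-ib_{k,l}t)^{-2}
\]
has norm at most $1$ on $\RR$. In particular it is bounded at infinity. It has no pole in the upper half-plane, so its norm at $t=i$ is at most $1$. This means
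\[
\|f(\xi)\|\leq\prod_{kl\leq N}(1+2b_{k,l})^2\leq\exp\Big(4\sum_{kl\leq N}b_{k,l}\Big),
\]
and we conclude by \eqref{eq:sum}.
\end{proof}

\subsection{Convergence and growth of the blocks}
\begin{proof}[Proof of Theorem~\ref{th:blocks}]
The expression to be bounded is a polynomial, so we may assume that $D_{N_j}(p_j)\neq0$ for all $j$. Put $y_1=y_n=0$ and choose complex numbers with
\[
y_j^2=-\tfrac14(p_{j-1}^2+p_j^2)-h(a_j)\quad(2\leq j\leq n-1),\qquad
x_j^2=-\tfrac12p_j^2-y_j^2-y_{j+1}^2\quad(1\leq j\leq n-1).
\]
Let $(e_k)$ be the standard basis of $\CC^5$, with indices taken modulo $5$, and set
\[
\xi_j=y_je_{2j-1}+x_je_{2j}+y_{j+1}e_{2j+1},\qquad\eta_j=\xi_j-\xi_{j-1}.
\]
Then $\xi_j\cdot\xi_j=-\frac12p_j^2$. The only basis vector shared by $\xi_{j-1}$ and $\xi_j$ is $e_{2j-1}$, so $\xi_{j-1}\cdot\xi_j=y_j^2$. It follows that
\[
h_{\xi_j}=h(p_j),\qquad\tfrac12\eta_j\cdot\eta_j=h(a_j),\qquad|\xi_j|\leq C(1+|\ba|+|\bp|).
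\]
Substituting \eqref{eq:WE} in \eqref{eq:block}, we get
\[
F_{\bN}=\Big\langle\mathbf 1,\ E_{\eta_{n-1}}^{0,N_{n-2}}\,\Pi_{N_{n-2}}(\xi_{n-2})\cdots E_{\eta_3}^{N_3,N_2}\,\Pi_{N_2}(\xi_2)\,E_{\eta_2}^{N_2,0}\,\mathbf 1\Big\rangle .
\]
Lemmas~\ref{lem:E} and~\ref{lem:Pi} now give the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blocks}]
We may assume $r\geq1$. Every zero of $D_N(p)$ is a zero of $\Up(Q+p)$ of at least the same multiplicity, so their quotient is entire. We claim that, for $|\Re p|\leq r$ and $y=\Im p$,
\begin{equation}\label{eq:UD}
\big|\Up(Q+p)/D_N(p)\big|\leq C_r\exp\big(C_r\sqrt N+Cy^2-\phi(y)\big).
\end{equation}
If $|y|\geq r$, then $\Re p^2\leq0$, so $|D_N(p)|\geq1$ and Lemma~\ref{lem:Ups} applies. For $|y|\leq r$, fix a circle centred at $0$ whose radius exceeds $2r$ and differs from every $p_{k,l}$. On this circle $|1-p^2/p_{k,l}^2|\geq e^{-C_r/p_{k,l}}$ for all $k,l$, so $|D_N|\geq e^{-C_r\sqrt N}$ by \eqref{eq:sum}. The maximum principle gives \eqref{eq:UD}.

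By \eqref{eq:UD} and Theorem~\ref{th:blocks}, the coefficient of index $\bN$ in $\widehat{\mathcal F}$ is entire, and on $T_r$ it is at most
\[
C_r\exp\Big((C_r+C|\Im\bp|)\sqrt{|\bN|}+C|\Im\bp|^2-\sum_j\phi(\Im p_j)\Big).
\]
So the series converges locally uniformly for $\bq$ in the unit polydisc. For $|q_j|\leq e^{-1}$, use $C|\Im\bp|\sqrt{|\bN|}\leq\frac12|\bN|+\frac12C^2|\Im\bp|^2$ and sum over $\bN$.
\end{proof}

\section{Local study II: contour deformation}
We integrate the variables $p_2,\dots,p_{n-2}$ one at a time, within a class of functions that is stable under this operation.

\subsection{Tame functions}
In this subsection and the next, $\bp$ may stand for any subfamily of the internal momenta, and $T_r$ is defined accordingly. A function on $T_r\times\Omega_L$ is \emph{rapidly decreasing} if it is $O((1+|\bp|)^{-M})$ for every $M$, uniformly on $T_r$ and locally uniformly in $w$.

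\begin{defi}
A meromorphic function $f(\ba,\bp;w)$, defined for all complex $\ba,\bp$ and for $w\in\Omega_L$, is \emph{tame} if the following conditions hold.
\begin{enumerate}[(T1)]
\item For every $r$ there is a finite product $\theta$ of nonzero real affine functions of $(\ba,\bp)$ such that $\theta f$ is holomorphic and rapidly decreasing on $T_r\times\Omega_L$.
\item The polar hyperplanes of $f$ avoid the origin and have finitely many directions.
\end{enumerate}
\end{defi}
By (T1), the poles of $f$ lie on sets $H\times\Omega_L$, where $H$ is a real hyperplane, and only finitely many such $H$ meet each $T_r$. These are the polar hyperplanes in (T2).

Superfluous factors can be removed from $\theta$. Indeed, suppose that $g$ is holomorphic and $\ell g$ is rapidly decreasing, with $\ell$ affine. Take a coordinate direction in which $\ell$ varies. Around any point, on one of the two circles of radii $\epsilon$ and $2\epsilon$ in that direction, $|\ell|$ is at least a fixed multiple of $\epsilon$. By the maximum principle, $g$ is rapidly decreasing on every smaller $T_{r'}$. We may therefore assume that the factors of $\theta$ are equations of polar hyperplanes, each repeated according to its order. By Cauchy's estimates, the derivatives of $\theta f$ are also rapidly decreasing on every smaller $T_{r'}$.

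\begin{prop}\label{prop:tame}
If $L$ is large enough, then $\varrho\mathcal B$ is tame. Its polar hyperplanes are among
\begin{equation}\label{eq:vertex}
\pm p_{k-1}\pm a_k\pm p_k+Q+\lambda=0,\qquad2\leq k\leq n-1,\quad\lambda\in\Lambda,
\end{equation}
with order at most $d(\lambda)$.
\end{prop}
\begin{proof}
We have
\[
\varrho\mathcal B=\prod_{k=2}^{n-1}K(p_{k-1},a_k,p_k)\prod_{j=2}^{n-2}e^{-(\tau_j+\tilde\tau_j)h(p_j)}\;\widehat{\mathcal F}(\ba,\bp;e^{-\tau})\,\widehat{\mathcal F}(\ba,-\bp;e^{-\tilde\tau}).
\]
By Corollary~\ref{cor:blocks}, only the factors $K$ have poles. This gives the list \eqref{eq:vertex} and (T2).

Let $y_1,y_2,y_3$ be real and $Y=\max_k|y_k|$. Since $y_k^2\ln\frac{1+3Y}{1+|y_k|}\leq3Y^2$,
\[
\sum_{\pm,\pm}\phi\Big(\frac{y_1\pm y_2\pm y_3}2\Big)\leq(y_1^2+y_2^2+y_3^2)\ln(1+3Y)\leq\sum_{k=1}^3\phi(y_k)+9Y^2 .
\]
Multiply each factor $1/\Up$ in $K(x_1,x_2,x_3)$ by the polynomial that cancels its poles in the relevant closed strip. By Lemma~\ref{lem:Ups}, for $|\Re x_k|\leq r$ and $y_k=\Im x_k$ the resulting product is at most $C_r\exp(\sum_k\phi(y_k)+CY^2)$.

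Each internal momentum occurs in two factors $K$. For $L\geq1$, the two terms $\phi(\Im p_j)$ so produced cancel against those from the two factors $\widehat{\mathcal F}$. Finally, $h(p_j)=\frac14(\Im p_j)^2+O_r(1+|\Im p_j|)$ on $T_r$. For a suitable $\theta$ we obtain on $T_r\times\Omega_L$
\[
|\theta\varrho\mathcal B|\leq\exp\Big(\big(C-\tfrac L2\big)|\Im\bp|^2+C_r(1+|w|)(1+|\Im\bp|)\Big).
\]
As $C$ does not depend on $r$, any $L>\max(1,2C)$ gives (T1).
\end{proof}

\subsection{Pinching of the contour}
Let $f(x,t;w)$ be tame, where $t$ is one of the internal momenta and $x$ collects the other variables. The polar hyperplanes that involve $t$ can be written as
\[
u(x)+t=0\quad\text{(left poles)}\qquad\text{or}\qquad v(x)-t=0\quad\text{(right poles)},
\]
with $u,v$ real affine and $u(0),v(0)>0$. We call the functions $-u$ and $v$ the \emph{positions} of these poles.

\begin{lemm}[Pinching lemma]\label{lem:pinch}
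The function $g(x;w)=\int_{i\RR}f(x,t;w)\frac{dt}{2\pi i}$, which is holomorphic for $x$ in some $T_\delta$, extends to a tame function. Let $H$ be a real hyperplane in the variables $x$.
\begin{enumerate}[(a)]
\item If $H$ is not of the form $\{u+v=0\}$, the order of the pole of $g$ along $H$ is at most that of $f$ along $H\times\CC$.
\item Suppose that $H\times\CC$ is not polar for $f$, and that no three positions coincide identically on $H$. Near a generic point of $H$, the function $g$ is then a holomorphic function plus a sum of terms $g_{u,v}/(u+v)^{m+m'-1}$, one for each pair with $H=\{u+v=0\}$. Here $m,m'$ are any upper bounds for the orders of the two poles, $g_{u,v}$ is holomorphic, and
\[
g_{u,v}=\binom{m+m'-2}{m-1}\Big[(u+t)^m(v-t)^{m'}f\Big]_{t=v}\qquad\text{on }H .
\]
\end{enumerate}
\end{lemm}
\begin{proof}
There are finitely many directions, and only finitely many of the numbers $u(0),v(0)$ lie below any given bound. So if $\Re x$ stays in a bounded set, only finitely many of the $\Re u(x),\Re v(x)$ ever lie below a given bound.

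Call $x$ regular if no $u+v$ vanishes at $x$, and if $x$ lies on no polar hyperplane of $f$ that is independent of $t$. For regular $x$, choose a real $\sigma<\inf_v\Re v(x)$ different from every $-\Re u(x)$, and put
\begin{equation}\label{eq:cont}
g(x;w)=\int_{\sigma+i\RR}f\,\frac{dt}{2\pi i}+\sum\operatorname*{Res}_{t=-u(x)}f .
\end{equation}
The sum is over the finitely many distinct points $-u(x)$ with real part larger than $\sigma$. By Cauchy's theorem the right side does not depend on $\sigma$. For $x\in T_\delta$ we may take $\sigma=0$, and we recover the original integral. Locally in $x$, the sum is the integral of $f$ over a fixed contour which surrounds these left poles and no other pole. Hence $g$ is holomorphic at regular points. The same argument, applied after multiplying $f$ by a power of the equation of $H$, proves (a).

We check (T1). By compactness, the real parts of the points of $T_r$ can be covered by finitely many open boxes, on each of which one value of $\sigma$ works and the line $\sigma+i\RR$ keeps a positive distance from all poles. Take $\theta$ from (T1) for $f$, with a large enough radius, and let $\theta_0$ be the product of its factors that do not involve $t$. Over each box, $\theta_0$ times the integral in \eqref{eq:cont} is holomorphic and rapidly decreasing. For generic $x$, each residue is a finite linear combination of $t$-derivatives of $\theta f$ at $t=-u(x)$, divided by $\theta_0$ and by products of functions $u'-u$ and $u+v$. Clearing these denominators gives (T1) for $g$. A polar hyperplane of $g$ contains no regular point, so (T2) holds as well.

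In case (b), at a generic point of $H$ the poles are isolated or meet in pairs. Isolated left poles and pairs of left poles contribute holomorphic functions to \eqref{eq:cont}. If a left pole meets a right pole, then $\varphi=(u+t)^m(v-t)^{m'}f$ is holomorphic near the meeting point, and the contribution is
\[
\frac1{(m-1)!}\,\partial_t^{m-1}\Big[\frac{\varphi}{(v-t)^{m'}}\Big]_{t=-u}.
\]
Its most singular term is the one where all derivatives fall on $(v-t)^{-m'}$. This proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{th:local}}
Fix $L$ as in Proposition~\ref{prop:tame}. Let $I_2=\varrho\mathcal B$, and for $2\leq j\leq n-2$ let $I_{j+1}$ be the continuation of $\int_{i\RR}I_j\frac{dp_j}{2\pi i}$. By Lemma~\ref{lem:pinch}, each $I_j$ is tame. It is even in each of the variables $a_k,p_k$ on which it depends, and $I_{n-1}=I$ near $\ba=0$. The polar hyperplanes of $I_{n-1}$ are locally finite and have finitely many directions. Taking one Weierstrass product for each direction gives the denominator $\Theta$. This proves (1).

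\smallskip
\emph{Proof of (2).} We show by induction that every polar hyperplane of $I_j$ is of one of three types:
\begin{enumerate}[(A)]
\item a hyperplane \eqref{eq:vertex} with $k>j$, with order at most $d(\lambda)$;
\item a hyperplane $\pm a_1\pm\dots\pm a_j\pm p_j+(j-1)Q+\lambda=0$ with $\lambda\in\Lambda$, with order at most $d(\lambda)$;
\item a hyperplane that involves only variables among $a_1,\dots,a_j,p_j$, and does not involve both $a_1$ and $p_j$.
\end{enumerate}
For $j=2$ this is Proposition~\ref{prop:tame}. For $j=n-1$ it gives (2), since $p_{n-1}=a_n$.

Assume the claim for some $j\leq n-2$, and apply Lemma~\ref{lem:pinch} with $t=p_j$. The positions are of two kinds. The \emph{old} ones come from types (B) and (C), and depend only on $a_1,\dots,a_j$. The \emph{new} ones come from type (A) with $k=j+1$, and depend only on $a_{j+1},p_{j+1}$.

Let $H$ be a polar hyperplane of $I_{j+1}$. If it involves a variable other than $a_1,\dots,a_{j+1},p_{j+1}$, then it is not of the form $\{u+v=0\}$, and part (a) shows that it is of type (A) for $j+1$. Otherwise, either it is of type (C) for $j+1$, or it involves both $a_1$ and $p_{j+1}$.

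In the last case $H\times\CC$ is not polar for $I_j$. Two distinct old positions cannot coincide on $H$, since their difference would be a nonzero multiple of the equation of $H$, and so would involve $p_{j+1}$. Two distinct new positions cannot coincide on $H$ either, since their difference does not involve $a_1$. Hence part (b) applies, and each pair with $H=\{u+v=0\}$ consists of a new pole and an old one. The old one involves $a_1$ and $p_j$, so it is of type (B). If $\lambda',\lambda''$ are the parameters of the two poles, then
\[
u+v=\pm a_1\pm\dots\pm a_{j+1}\pm p_{j+1}+jQ+\lambda'+\lambda'' .
\]
The sum $\lambda'+\lambda''$ is determined by $H$. By \eqref{eq:super}, each such pair contributes a pole of order at most $d(\lambda'+\lambda'')$. So $H$ is of type (B) for $j+1$.

\smallskip
\emph{Proof of (3).} Put
\[
\ell_k=-p_{k-1}+a_k+p_k+Q+\lambda_k,\qquad y_{j,\lambda}=a_1+\dots+a_j+p_j+(j-1)Q+\lambda .
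\]
Then $\ell_2+\dots+\ell_j=y_{j,\lambda_2+\dots+\lambda_j}$ and $y_{n-1,\lambda}=\gamma s+\lambda$. The subspace $\{\ell_2=\dots=\ell_j=0\}$ is contained in no hyperplane \eqref{eq:vertex} other than those defining it. Indeed, a linear combination of the $\ell_k$ that involves only one of $a_2,\dots,a_{n-1}$ is a multiple of a single $\ell_k$. The restrictions in the following formula are therefore well defined. We claim that, on $\{y_{j,\lambda}=0\}$,
\begin{equation}\label{eq:ind}
y_{j,\lambda}^{d(\lambda)}\,I_j=\sum_{\lambda_2+\dots+\lambda_j=\lambda}b_{\lambda_2,\dots,\lambda_j}\Big[I_2\prod_{k=2}^j\ell_k^{d(\lambda_k)}\Big]_{\ell_2=\dots=\ell_j=0},
\end{equation}
where $b_{\lambda_2,\dots,\lambda_j}\neq0$ exactly when $\sum_{k\leq j}(d(\lambda_k)-1)=d(\lambda)-1$.

For $j=2$ this holds with $b=1$. For the induction step, apply Lemma~\ref{lem:pinch}(b) to $H=\{y_{j+1,\lambda}=0\}$. By the proof of (2), the possible pairs are
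\[
u+t=y_{j,\lambda'},\qquad v-t=\ell_{j+1},\qquad\lambda'+\lambda_{j+1}=\lambda,
\]
and their images under $t\mapsto-t$. Since $I_j$ is even in $t$, a pair and its image have the same leading coefficient. Take $m=d(\lambda')$ and $m'=d(\lambda_{j+1})$. If one of the two hyperplanes is not in fact polar, the bracket in (b) vanishes, so it does no harm to include the pair. We obtain \eqref{eq:ind} for $j+1$, with
\[
b_{\lambda_2,\dots,\lambda_{j+1}}=2\binom{m+m'-2}{m-1}b_{\lambda_2,\dots,\lambda_j}\quad\text{if }m+m'-1=d(\lambda),
\]
and with $b_{\lambda_2,\dots,\lambda_{j+1}}=0$ otherwise. The criterion for $b\neq0$ follows from \eqref{eq:super}.

Finally take $j=n-1$. The equations $\ell_2=\dots=\ell_{n-1}=0$ give $\bp=\bp^{\bla}$. On $\{\ell_k=0\}$, the function $\ell_k^{d(\lambda_k)}K(p_{k-1},a_k,p_k)$ is a nonzero constant divided by
\[
\Up\big(Q-p_{k-1}+\tfrac{\lambda_k}2\big)\,\Up\big(\alpha_k+\tfrac{\lambda_k}2\big)\,\Up\big(Q+p_k+\tfrac{\lambda_k}2\big).
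\]
Since $Q-p_1=\alpha_1$ and $Q+p_{n-1}=\alpha_n$, formula \eqref{eq:ind} becomes \eqref{eq:lead}.\qed

\section{Proof of the main theorem}
We say that $G_n$ \emph{continues near} $\bz^0\in\mathcal Z_n$ if there are a neighbourhood $\mathcal O$ of $\bz^0$ and a denominator $\Theta$ such that $\Theta G_n$ extends from $\mathcal S_n\times\mathcal O$ to a real analytic function on $\CC^n\times\mathcal O$ which is holomorphic in $\bal$. In that case $G_n(\cdot\,;\bz)$ is meromorphic on $\CC^n$ for every $\bz\in\mathcal O$.

Two observations will be used repeatedly. By (P2), a hyperplane that meets $\mathcal S_n$ is never polar. Also, if a zero hyperplane $\{\ell=0\}$ of $\Theta$ is polar for no $\bz\in\mathcal O$, it can be removed from $\Theta$. This is because a function of the above class that vanishes on $\{\ell=0\}\times\mathcal O$ stays in the class after division by $\ell$.

\subsection{Ordered configurations}
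\begin{prop}\label{prop:ordered}
$G_n$ continues near every ordered configuration. If $w(\bz)\in\Omega_L$, the continuation is given by \eqref{eq:GI} and Theorem~\ref{th:local}.
\end{prop}
\begin{proof}
Take a closed cube $A\subset(Q/2,Q)^n$ on which $|\ba|<\delta$. For $\bal\in A$ and imaginary $\bp$ we have $h(p_j)>0$. We also have $\varrho\geq0$, because its factors come in complex conjugate pairs.

Fix $t\in(0,1)$. Every point of the torus $\{|q_j|=t\text{ for all }j\}$ equals $\bq(\bz)$ for some $\bz$ in a fixed compact subset of $\mathcal Z_n$. We average \eqref{eq:GI} over this torus. By (P3) and Parseval's identity,
\begin{equation}\label{eq:Pars}
\sup_{\bal\in A}\int_{(i\RR)^{n-3}}\varrho\;\prod_{j=2}^{n-2}t^{2h(p_j)}\sum_{\bN}|F_{\bN}|^2t^{2|\bN|}\,|d\bp|<\infty .
\end{equation}
Suppose that all $|e^{-\tau_j}|$ and $|e^{-\tilde\tau_j}|$ are at most $t'<t$. By the Cauchy--Schwarz inequality, $|\varrho\mathcal B|$ is bounded by $(1-(t'/t)^2)^{3-n}$ times the integrand of \eqref{eq:Pars}. Hence \eqref{eq:I} defines a locally bounded measurable function on $A\times\Omega_0$, holomorphic in $w$.

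By Theorem~\ref{th:local}(1) and Lemma~\ref{lem:Hartogs}, $\Theta I$ extends holomorphically to $\CC^n\times\Omega_0$. Thus $\Theta$ times the right side of \eqref{eq:GI} has the required regularity near every ordered $\bz$. It equals $\Theta G_n$ for $\bal\in A$, and so for all $\bal\in\mathcal S_n$ by (P2).
\end{proof}

\subsection{Arbitrary configurations}
\begin{prop}\label{prop:all}
$G_n$ continues near every $\bz^0\in\mathcal Z_n$.
\end{prop}
\begin{proof}
Choose a point $z_0$ whose distances to the $z_j^0$ are nonzero and distinct, and then a point $z_{n+1}$ very far away. The ratios $|z_j^0-z_0|/|z_j^0-z_{n+1}|$ are then distinct, and by (P1) we may relabel the points so that they increase with $j$. The configuration $(z_0,\bz^0,z_{n+1})$ is ordered. By Proposition~\ref{prop:ordered}, $G_{n+2}$ continues near it, with some denominator $\Theta$.

Fix $\bal^0\in\mathcal S_n$. The point $(0,\bal^0,0)$ lies in $\mathcal S_{n+2}$, so the finitely many zero hyperplanes of $\Theta$ through it can be removed. Then $\Theta(0,\cdot\,,0)$ is a denominator on $\CC^n$. By (P1), setting the two additional weights equal to $0$ gives the continuation of $G_n$.
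\end{proof}

This proves Theorem~\ref{th:main}(1). It also lets us pass from one configuration to another. Cover $\mathcal Z_n$ by countably many neighbourhoods as above, and let $H$ be a real hyperplane. Take a line transverse to $H$, through a point of $H$ that lies on no other zero hyperplane of the corresponding denominators. The Laurent coefficients of $G_n$ along this line are real analytic functions on the connected set $\mathcal Z_n$. Therefore:
\begin{equation}\label{eq:prop}
\parbox{0.82\textwidth}{\emph{an upper bound on the order of the pole of $G_n(\cdot\,;\bz)$ along $H$ that holds for $\bz$ in a nonempty open set holds for all $\bz\in\mathcal Z_n$.}}
\end{equation}

\subsection{Reflection and location of the poles}
Let $\mathcal Z_n^L$ be the nonempty open set of configurations with $w(\bz)\in\Omega_L$. For $\bz\in\mathcal Z_n^L$, the reflection relation follows from \eqref{eq:GI} and \eqref{eq:R2}, because $U$ and $I$ are even in each $a_j$. For generic $\bal$, both sides of the relation are real analytic on $\mathcal Z_n$. So it holds for every $\bz$, which is Theorem~\ref{th:main}(3).

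\begin{prop}\label{prop:upper}
For every $\bz\in\mathcal Z_n$, each polar hyperplane $H$ of $G_n(\cdot\,;\bz)$ is one of the $H_{\varepsilon,\lambda}$, and has order at most $d(\lambda)$.
\end{prop}
\begin{proof}
Suppose first that $H$ involves at least two variables. The statement is invariant under relabelling, so by (P1) we may assume that $H$ involves $\alpha_1$ and $\alpha_n$. Theorem~\ref{th:local}(2) gives the claim on $\mathcal Z_n^L$, and \eqref{eq:prop} gives it everywhere. This argument applies to every $n\geq4$.

It remains to exclude the hyperplanes $H=\{\alpha_1=\beta\}$ with $\beta\in\RR$.

\emph{Case $\beta<Q$.} Choose $n'>n$ so large that $\beta+(n'-1)Q>2Q$, and add points to $\bz$ to form $\bz'\in\mathcal Z_{n'}$. Consider the subspace
\[
E=\{\alpha_1=\beta,\ \alpha_{n+1}=\dots=\alpha_{n'}=0\}\subset\CC^{n'} .
\]
By the first part of the proof, a polar hyperplane of $G_{n'}(\cdot\,;\bz')$ involves either one variable or all of them. If it contained $E$, it would have to be $\{\alpha_1=\beta\}$, or $\{\alpha_j=0\}$ with $j>n$. These hyperplanes meet $\mathcal S_{n'}$, so they are not polar. Hence $G_{n'}(\cdot\,;\bz')$ is holomorphic near generic points of $E$. By (P1) and the identity theorem, its restriction to $\{\alpha_{n+1}=\dots=\alpha_{n'}=0\}$ is $G_n(\cdot\,;\bz)$. So $H$ is not polar.

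\emph{Case $\beta=Q$.} The hyperplane passes through $\ba=0$, where $I$ is holomorphic. We conclude by \eqref{eq:prop}.

\emph{Case $\beta>Q$.} By \eqref{eq:R}, $R$ is holomorphic at $\beta$. The reflection relation reduces this case to the first one.
\end{proof}

All zero hyperplanes other than the $H_{\varepsilon,\lambda}$ can now be removed, locally, from the denominators. This proves Theorem~\ref{th:main}(4).

\subsection{All the poles occur}
By the reflection relation, it suffices to show that the order along $H=\{\gamma s+\lambda=0\}$ is exactly $d(\lambda)$. Let $\mathcal G(\bal;\bz)$ be the restriction of $(\gamma s+\lambda)^{d(\lambda)}G_n(\bal;\bz)$ to $H$. We must prove that $\mathcal G(\cdot\,;\bz)\not\equiv0$ for \emph{every} $\bz$. We do so by finding a curve in $H$ along which one term of \eqref{eq:lead} dominates and has a trivial block.

For $\beta,\beta'\in\CC$ and $|\bla|=\lambda$, let $o(\bla)$ be the sum of the orders of vanishing of $\Up$ at $\beta+\frac{\lambda_2}2$ and at $\beta'+\frac{\lambda_{n-1}}2$.

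\begin{lemm}\label{lem:choice}
There are $\beta,\beta'$ for which $o$ attains its maximum at a single $\bla^*$, and:
\begin{enumerate}
\item $c_{\bla^*}\neq0$, and $\lambda_j^*=0$ for $2<j<n-1$;
\item the number $p^*=\beta'-Q+\lambda^*_{n-1}$ equals $\pm(\beta'-Q)$ and differs from every $\pm p_{k,l}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Suppose that $\gamma^2$ is irrational. There are unique representations $\lambda=k\gamma+4l/\gamma$ and $\lambda_j=k_j\gamma+4l_j/\gamma$, and they satisfy $\sum_jk_j=k$ and $\sum_jl_j=l$. Take $\beta=Q-k\gamma/2$ and $\beta'=Q-2l/\gamma$. Then $\Up(\beta+\lambda_2/2)=0$ if and only if $k_2=k$, and $\Up(\beta'+\lambda_{n-1}/2)=0$ if and only if $l_{n-1}=l$. All zeros are simple. So the maximum $o=2$ is attained only at $\bla^*=(k\gamma,0,\dots,0,4l/\gamma)$. Here $c_{\bla^*}\neq0$ since $d=1$ on $\Lambda$. Moreover $p^*=2l/\gamma=Q-\beta'$, which satisfies (2) by irrationality.

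Suppose that $\gamma^2$ is rational. Choose $\lambda_0\in\gamma\NN\cap\frac4\gamma\NN$ with $\lambda_0>\lambda$. Take $\beta=Q+(\lambda_0-\lambda)/2$ and any nonreal $\beta'$. Then $o(\bla)=d(\lambda_0-\lambda')$, where $\lambda'=\lambda_3+\dots+\lambda_{n-1}$. If $\lambda'=k'\gamma+4l'/\gamma$ is nonzero, adding $(k',l')$ maps the representations of $\lambda_0-\lambda'$ injectively to those of $\lambda_0$. The image misses at least one of $(\lambda_0/\gamma,0)$ and $(0,\gamma\lambda_0/4)$. Hence $d(\lambda_0-\lambda')<d(\lambda_0)$, and the maximum is attained only at $\bla^*=(\lambda,0,\dots,0)$. Here $c_{\bla^*}\neq0$ since $d(0)=1$, and $p^*=\beta'-Q$ is not real.
\end{proof}

For an integer $M\geq2$, consider the curve $\bal(t)$ in $H$ given by
\[
\alpha_1=\beta+t^M,\qquad\alpha_n=\beta'+t^M,\qquad\alpha_3=\dots=\alpha_{n-1}=t,\qquad\alpha_2=2Q-\lambda-\sum_{j\neq2}\alpha_j .
\]
The sum $\sum_j\varepsilon_j\alpha_j(t)$ is constant only if all the signs $\varepsilon_j$ are equal. So the curve is contained in no $H_{\varepsilon,\lambda'}$ other than $H$. By Propositions~\ref{prop:all} and~\ref{prop:upper}, $\mathcal G(\bal(t);\bz)$ has a Laurent expansion at $t=0$ whose coefficients are real analytic on $\mathcal Z_n$.

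For $\bz\in\mathcal Z_n^L$ we compute the leading coefficient from \eqref{eq:GI} and \eqref{eq:lead}. Each of the functions $\alpha_2,\dots,\alpha_{n-1},p_2^{\bla},\dots,p_{n-2}^{\bla}$ has nonzero derivative at $t=0$, and its value there does not depend on $M$. Hence $g_{\bla}(\bal(t))$ has a finite order at $t=0$ which is independent of $M$. By Corollary~\ref{cor:blocks}, the order of the pole of $\mathcal B(\ba,\bp^{\bla};w)$ at $t=0$ is bounded independently of $M$ and $w$. On the other hand, the denominator in \eqref{eq:lead} vanishes to order exactly $M\,o(\bla)$.

At $t=0$, every $p_j^{\bla^*}$ equals $p^*$. By Lemma~\ref{lem:choice}(2), Theorem~\ref{th:blocks} and \eqref{eq:sum}, the series $\mathcal F$ converges uniformly near this point, since $|D_N|\geq e^{-O(\sqrt N)}$ near $p^*$. By \eqref{eq:trivial}, the factor $\mathcal B(\ba,\bp^{\bla^*};w(\bz))$ therefore tends to $\prod_j|q_j(\bz)|^{2h(p^*)}$ as $t\to0$.

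If $M$ is large, the term $\bla^*$ thus has strictly lower order in $t$ than every other term of the finite sum \eqref{eq:lead}. The factor $\hat\mu^{-s}\prod_j\Up(\alpha_j)$ in \eqref{eq:GI} does not depend on $\bz$ and is not identically zero on the curve. So there are an integer $m$ and a constant $\kappa\neq0$, both independent of $\bz$, such that the coefficient of $t^m$ in $\mathcal G(\bal(t);\bz)$ is
\begin{equation}\label{eq:coef}
\kappa\,U(\bal(0);\bz)\prod_{j=2}^{n-2}|q_j(\bz)|^{2h(p^*)}
\end{equation}
for $\bz\in\mathcal Z_n^L$. Both this coefficient and \eqref{eq:coef} are real analytic on $\mathcal Z_n$, so they agree everywhere. The function \eqref{eq:coef} never vanishes. Hence $\mathcal G(\cdot\,;\bz)\not\equiv0$ for every $\bz\in\mathcal Z_n$. Together with Proposition~\ref{prop:upper}, this proves part (2) and completes the proof of Theorem~\ref{th:main}.\qed

\begin{rema}[The regularized path integral]
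In the pencil region, \cite{Hua} obtains the continuation as a limit of regularized GMC expectations. Theorem~\ref{th:main} concerns the continued function itself. We do not claim that those expectations converge outside the pencil region.
\end{rema}

\appendix
\section{Growth of the Upsilon function}\label{app:Ups}
\begin{proof}[Proof of Lemma~\ref{lem:Ups}]
First let $|x-\frac Q2|\leq\frac\gamma4$, and use \eqref{eq:Ups} at the point $x+iy$. For $t\leq1/|y|$, Taylor expansion shows that the bracket is $O(y^2t+y^4t^2)$, so this range contributes $O(y^2)$. For $t\geq1/|y|$, we have $|\sinh(\zeta t/2)|^2\leq e^{\gamma t/4}$. The quotient in the bracket is then $O(t^{-2})$, and it also contributes $O(y^2)$. What remains is
\[
\zeta^2\int_{1/|y|}^\infty e^{-t}\frac{dt}t=\zeta^2\big(\ln|y|+O(1)\big),
\]
whose real part is $-\phi(y)+O(y^2)$.

A general $x\in[-r,r]$ is reached by $O_r(1)$ applications of \eqref{eq:shift} with $b=\gamma/2$. By Stirling's formula they change $\ln|\Up|$ by $O_r(\ln(2|y|))$, which is at most $y^2+C_r$.
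\end{proof}

\section{Poles of the inverse Gram matrix}\label{app:Gram}
\begin{proof}[Proof of Lemma~\ref{lem:Gram}]
The Kac formula \cite{KR} states that $\det S_N(h)$ is a nonzero constant, independent of $c$, times
\[
\prod_{kl\leq N}\big(h-h(p_{k,l})\big)^{\operatorname{par}(N-kl)} .
\]
Suppose that $\gamma^2$ is irrational, so that the numbers $h(p_{k,l})$ are distinct. At $h_0=h(p_{k,l})$ the Shapovalov form first degenerates at level $kl$, and a nonzero vector in its kernel at that level is singular. This vector generates a Verma submodule contained in the kernel. Hence $S_N(h_0)$ has corank at least $\operatorname{par}(N-kl)$.

The corank is the number of invariant factors of $S_N$ over $\CC[h]$ that vanish at $h_0$. By the Kac formula, their orders of vanishing add up to $\operatorname{par}(N-kl)$. So each of them vanishes simply, and $S_N^{-1}$ has at most a simple pole at $h_0$. This proves the lemma for irrational $\gamma^2$.

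For general $\gamma$, divide the entries of $D_N\operatorname{adj}S_N$ by $\det S_N$, as polynomials in $p^2$. The remainders depend continuously on $\gamma$ and vanish when $\gamma^2$ is irrational. Hence they always vanish.
\end{proof}

\section{Proof of the lemma of Hartogs type}\label{app:Hartogs}
\begin{proof}[Proof of Lemma~\ref{lem:Hartogs}]
We may take $A=[-1,1]^n$. Let $f_\nu(w)$, for $\nu\in\NN^n$, be the coefficients of $f(\cdot\,,w)$ with respect to the products $\mathsf T_\nu$ of Chebyshev polynomials. They are holomorphic on $\Omega$ and locally bounded, uniformly in $\nu$.

Let $B\subset\Omega'$ be a closed ball. For $w\in B$, the $f_\nu(w)$ are, up to bounded factors, the Laurent coefficients of the function obtained by substituting $x_j=(\zeta_j+\zeta_j^{-1})/2$. That function is holomorphic on $(\CC\setminus\{0\})^n$, so Cauchy's estimates give $\sup_B|f_\nu|^{1/|\nu|}\to0$ as $|\nu|\to\infty$.

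Let $X\subset\Omega$ be compact. Hadamard's three circles theorem, applied along chains of balls, gives $\vartheta\in(0,1)$ and a compact set $X'\subset\Omega$ such that
\[
\sup_X|g|\leq\big(\sup_B|g|\big)^\vartheta\big(\sup_{X'}|g|\big)^{1-\vartheta}
\]
for every holomorphic $g$ on $\Omega$. Hence $\sup_X|f_\nu|^{1/|\nu|}\to0$. Since $|\mathsf T_\nu(x)|\leq(1+2|x|)^{|\nu|}$, the series $\sum_\nu f_\nu(w)\mathsf T_\nu(x)$ converges locally uniformly on $\CC^n\times\Omega$. Its sum equals $f$ on $A\times\Omega'$, and so on $A\times\Omega$ by the identity theorem in $w$.
\end{proof}

\end{document}
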